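\documentclass[12pt]{article}
\usepackage{amsmath,amssymb}
\usepackage[margin=30mm]{geometry}
\newcommand{\Z}{\mathbb Z}
\newcommand{\E}{\mathbb E}
\renewcommand{\P}{\mathbb P}
\newcommand{\Pf}{\operatorname{Pf}}
\newcommand{\pf}{\noindent{\bf Proof}: }
\newcommand{\qed}{\hspace*{\fill}$\Box$\medskip}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}

\begin{document}
\title{Ising Boundary Correlations for the\\ Critical Hard-Core Model on $\Z^2$}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
The hard-core model on $\Z^2$ has long been expected to lie in the universality class of the Ising model. It has no known exact solution, is not a small perturbation of a solvable model, and has no spin-flip symmetry. We prove the prediction for the boundary partition functions of the half-plane. At every critical activity, the weight of changing the boundary condition between even and odd at $2k$ distant points converges, after normalization, to $\Pf(1/(x_j-x_i))$. This is the M\"obius covariant limit of the critical Ising model. In particular the boundary exponent is exactly $1/2$.

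The proof has two steps. We obtain the Pfaffian structure by exchanging clusters between two independent samples, once directly and once after shifting one sample. We then raise the boundary by two rows, which gives an equation for the kernel of the Pfaffian whose only admissible solution is $1/x$.
\end{abstract}

\section{Introduction}
On a finite graph, the hard-core model with activity $\lambda$ chooses an independent set $I$ with probability proportional to $\lambda^{|I|}$. The normalizing sum is the partition function. On $\Z^2$, where the model is also called hard squares, there is one Gibbs state for small $\lambda$, while an even and an odd state coexist for large $\lambda$.

Most rigorous work on the square lattice asks where this change occurs. Uniqueness is known for $\lambda<2.538$ \cite{sssy}. Blanca, Galvin, Randall and Tetali \cite{bgrt} proved coexistence, and slow mixing on the torus, for $\lambda>5.3646$. They did so by counting fault lines, the vacant paths that separate even regions from odd ones. With Chen they lowered the bound to $5.3506$ \cite{bcgrt}. Numerical studies indicate a single transition near $3.796$, with the critical exponents of the planar Ising model \cite{bet,gb}. This paper is about the prediction of Ising behavior.

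The usual routes to such a statement are closed. Hard squares is believed not to be integrable \cite{ajjmm,op}, so the methods behind results such as \cite{adhlm} do not apply. Boundary correlations of non-integrable Ising models have been computed by renormalization, but only for weak perturbations \cite{cgg}. The closest non-perturbative result is that of Aizenman, Duminil-Copin, Tassion and Warzel \cite{adtw}. They proved an asymptotic Pfaffian formula for finite-range Ising ferromagnets, using random currents and hence spin-flip symmetry, without identifying its kernel. Reflection positivity has recently given isotropy of two-point functions in some non-integrable models \cite{qiu}, but not the values of exponents. To our knowledge, no critical exponent of hard squares has been determined rigorously.

Let $\Lambda_r=[-r,r]^2$, and let $m(r)$ be the difference between the occupation probabilities of the origin under the even and odd boundary conditions on $\Lambda_r$. Call $\lambda$ \emph{critical} if the Gibbs state is unique but $m(r)$ does not decay exponentially. We show along the way that every boundary point of the coexistence region is critical (Theorem~\ref{cross}). So there is a critical activity in $[2.538,5.3506]$, and if the conjectured threshold $\lambda_c$ exists then it is critical.

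In the half-plane $\{v:v_2\ge0\}$, impose the even boundary condition by deleting the odd vertices of the bottom row. Given even integers $p_1<\dots<p_{2k}$, impose the odd condition on $[p_1,p_2],\dots,[p_{2k-1},p_{2k}]$ by deleting the even vertices there instead. Let $Z(p_1,\dots,p_{2k})$ be the ratio of the new partition function to the old one, in the limit of large volume. Put $g(n)=Z(0,n)$. Thus $-\log g(n)$ is the free energy of a fault line joining two boundary points at distance $n$.

In both theorems $x_1<\dots<x_{2k}$ are fixed, $L\to\infty$ through even integers, and $p_i/L\to x_i$. A Pfaffian is specified by its entries for $i<j$.

\medskip
\noindent{\bf Our first main result}: At large distances the fault lines behave as free fermions.
\begin{theorem}\label{pfaff}
At every critical activity,
\[Z(p_1,\dots,p_{2k})=\Pf\big(g(p_j-p_i)\big)+o\big(g(L)^k\big).\]
\end{theorem}

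\noindent{\bf Our second main result}: The limit exists and is that of the Ising model.
\begin{theorem}\label{main}
At every critical activity,
\[\frac{Z(p_1,\dots,p_{2k})}{g(L)^k}\longrightarrow\Pf\Big(\frac1{x_j-x_i}\Big).\]
In particular $g(n)=n^{-1+o(1)}$.
\end{theorem}

For the critical Ising model, the corresponding ratios are boundary spin correlations of the dual model, and they have this same limit \cite{mw,gbk}. The limit is M\"obius covariant with weight $1/2$ at each point.

Theorem~\ref{main} also gives an analogue of Cardy's formula. Take two independent samples, one with even boundary and one with odd boundary on $[p_1,p_2]\cup[p_3,p_4]$. By identity (\ref{swap}) below, the probability that their symmetric difference connects the two intervals tends to
\[\frac{\chi^2}{1-\chi+\chi^2},\qquad\text{where }\chi=\frac{(x_2-x_1)(x_4-x_3)}{(x_3-x_1)(x_4-x_2)}.\]

We do not prove that there is only one critical activity. Nor do we compute bulk exponents or treat domains other than the half-plane.

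\medskip
\noindent{\bf Our techniques}: Two independent sets can be exchanged on any component of their symmetric difference \cite{bs,sheffield}. In the Ising model there is a second exchange, obtained by first flipping all spins of one sample, and the two together yield the Pfaffian. We replace the flip by a unit shift. The two exchanges then interfere where their clusters nearly meet. The first new ingredient, Lemma~\ref{miss}, shows that this is unlikely. The reason is that one of the clusters is confined to a set determined by one sample alone, and the other sample does not see that set.

The second new ingredient identifies the kernel. All small monotone perturbations of the boundary have proportional effects far away. So the effect of displacing the boundary can be read off from that of inserting a short odd interval, which Theorem~\ref{pfaff} computes. Since displacing the whole boundary changes nothing, we obtain a closed equation. This is a lattice form of Hadamard's variational formula, or of the boundary stress tensor in \cite{cardy,fw}.

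The supporting estimates adapt known ideas. The crossing bounds follow \cite{bdc,dst,dt} and use the theorem of K\"ohler-Schindler and Tassion \cite{kst}. Positive association for disagreement percolation appears in \cite{ahp}. The ratio limit theorem combines Kesten's approach to the incipient infinite cluster \cite{kesten} with the Carleson estimate of potential theory.

Section~\ref{back} sets up the tools and states the supporting estimates. Sections~\ref{secpf} and~\ref{secmain} prove the two theorems, and Section~\ref{bounds} proves the estimates.

\section{Combinatorial background}\label{back}
Distances are measured in $\ell^\infty$. Constants $c,C$ may depend on $\lambda$ and on fixed ratios of lengths, and $a\asymp b$ means $ca\le b\le Ca$.

\subsection{Spins and paths}
Give $v$ the spin $\sigma_v=+$ if it is even and occupied, or odd and vacant. Otherwise give it spin $-$. We allow activities to vary between vertices, with activity $0$ meaning deletion.

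In these variables the model satisfies the FKG lattice condition (see \cite{bs}). Hence increasing events are positively correlated, even after some spins are fixed. The measure increases when a fixed spin is raised, an odd activity is lowered, or an even activity is raised. The even and odd boundary conditions become $+$ and $-$, and an automorphism that reverses parity exchanges the two signs. By \emph{finite energy} we mean that a bounded local change costs a bounded factor.

A \emph{$+$ path} is a path of vacant odd vertices with diagonal steps. A \emph{$-$ path} is defined likewise with even vertices. Every unit square has a vacant diagonal. So a rectangle has a horizontal crossing of one given sign or a vertical crossing of the other; we call this \emph{duality}. No edge of $\Z^2$ crosses a $+$ path. Once an extremal $+$ path has been found by exploring from one side, the other side therefore has the $+$ boundary condition along it.

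\subsection{Pairs of independent sets}
Let $\sigma,\sigma'$ be independent samples. A vertex is \emph{positive} if $\sigma_v=+$ and $\sigma'_v=-$, and \emph{negative} in the opposite case. A \emph{cluster} is a component of the symmetric difference of the two independent sets. It is entirely positive or entirely negative. Exchanging the samples on a cluster again gives two independent sets.

We order pairs by $(\sigma,-\sigma')$. The product measure satisfies FKG for this order, and being positive is an increasing event. A vertex that is not positive is \emph{closed}. Positive paths use edges of $\Z^2$, while closed paths may also step diagonally. The $-$ paths of $\sigma$ and the $+$ paths of $\sigma'$ are closed.

\begin{theorem}\label{cross}
Every boundary point of the set of activities with multiple Gibbs states is critical. If $\lambda$ is critical and $\varepsilon>0$, there is $c>0$ with the following property. For large $r$, and any boundary conditions outside $\Lambda_{(1+2\varepsilon)r}$, each of a $+$ circuit, a $-$ circuit and a positive circuit surrounds $\Lambda_r$ within $\Lambda_{(1+\varepsilon)r}$ with probability at least $c$.
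\end{theorem}

By FKG, circuits can be chained into crossings of any corridor of fixed shape, provided that unfavorable conditioning stays at a distance comparable to its size. Favorable conditioning may be anywhere, and the favorably fixed vertices then count as part of the path. We call these consequences the \emph{crossing bounds}.

A \emph{switch} is a change that lowers some odd activities and raises some even ones. We call its initial state $-$ and its final state $+$. The ratio of the two partition functions is the expectation of an increasing function of the nearby spins, the \emph{likelihood ratio} of the switch. The \emph{interaction} of two disjoint switches is
\[J=\log\frac{Z^{++}Z^{--}}{Z^{+-}Z^{-+}}.\]
It is nonnegative, and it is additive when a switch is performed in stages.

Suppose that each $+$ state simply deletes some odd vertices and each $-$ state deletes some even ones. Sample $\sigma$ in state $++$ and $\sigma'$ in state $--$. Then
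\begin{equation}\label{swap}
e^{-J}=\P(\text{no positive path joins the two switches}).
\end{equation}
Indeed, exchanging all clusters that meet the second switch maps this event bijectively onto the pairs in states $+-$ and $-+$, and preserves weights.

\subsection{Influence near the boundary}
We need a one-parameter family of boundary conditions. Give each column of the half-plane a sign, and let $t\in[0,1]$. In a $+$ column, delete the bottom vertex if it is odd, and multiply by $t$ the activity of the odd vertex at height $1$ or $2$. Call the latter vertex \emph{marked}. In a $-$ column do the same with even vertices. This defines $Z_t(p)$ and $g_t$, and $t=1$ is the original model.

A change of sign between adjacent columns is a \emph{wall}. At all the walls we use, both bottom vertices are deleted.

At $t=0$ the graph is the original one raised by two rows, together with one isolated vertex per column, except that at each wall two of these vertices form an edge. Hence, for a set $p$ of $|p|$ walls,
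\begin{equation}\label{raise}
Z_0(p)=\Big(\frac{1+2\lambda}{(1+\lambda)^2}\Big)^{|p|}Z_1(p).
\end{equation}
Let $f_s$ be $\lambda/(1+\lambda t)$ times the indicator that all neighbors of the marked vertex in column $s$ are vacant. The $t$-derivative of the logarithm of a partition function is $\sum_s\langle f_s\rangle$. The function $f_s$ is decreasing in a $+$ column and increasing in a $-$ column.

Let $Q_r$ be the half-box of radius $r$ about a boundary point. We consider two geometries there. In the \emph{uniform} geometry all columns have the same sign. In the \emph{wall} geometry there is one wall, at the center.

An \emph{outer pair at radius $R$} consists of stochastically ordered measures $\nu\ge\nu'$, both obeying the given geometry in $Q_R$. We write $\delta(f)=\nu(f)-\nu'(f)$, and $\delta_R$ for the extreme pair, with $+$ and $-$ outside $Q_R$. Let $o$ be a vertex at height $5$ above the center. Put $\beta_t(R)=\delta_R(\sigma_o)$ in the uniform geometry and $\alpha_t(R)=\delta_R(\sigma_o)$ in the wall geometry.

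A switch \emph{of scale $R$} reverses the sign on a box or boundary interval of size $\asymp R$, within distance $CR$ of the center.

\begin{theorem}\label{infl}
Let $\lambda$ be critical, and let $\gamma$ denote $\beta_t$ or $\alpha_t$ according to the geometry. The following hold uniformly in $t$.
\begin{enumerate}
\item[(a)] Switches separated by an annulus or half-annulus of fixed shape have interaction at most $C$. The laws on one side, given any two configurations on the other side, have density ratio $\asymp1$. Two switches of scale $R$ at distance $\asymp R$ have interaction $\asymp1$.
\item[(b)] There is $\theta>0$ such that the following holds. Let $f,f'$ be increasing functions on $Q_r$, and let $\delta,\delta'$ be outer pairs at radius $R\ge100r$. Then
\[\delta(f)\delta'(f')=e^{O((r/R)^\theta)}\,\delta(f')\delta'(f).\]
\item[(c)] We have $\gamma(2R)\asymp\gamma(R)$. Under any conditions outside $Q_R$, a positive path joins $Q_r$ to the boundary of $Q_R$ with probability at most $C\gamma(R)/\gamma(r)$. A switch of scale $R$ at distance $\asymp R$ from the center gives $\delta(\sigma_o)\asymp\gamma(R)$. Its interaction with a switch of scale $r\le cR$ is $\asymp\gamma(R)/\gamma(r)$.
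\item[(d)] We have $\alpha_t(R)\asymp1/R$ and $\int_0^1\beta_t(R)\,dt\asymp R^{-2}$. For $A\ge1$ and $r\ge r_0(A)$ we have $\beta_t(Ar)\asymp A^{-2}\beta_t(r)$, with constants independent of $A$. Consequently, for each $\varepsilon>0$ and all $r\le R$,
\[c_\varepsilon(r/R)^{2+\varepsilon}\le\beta_t(R)/\beta_t(r)\le C_\varepsilon(r/R)^{2-\varepsilon}.\]
\end{enumerate}
\end{theorem}

Distant boundary conditions thus have vanishing influence, so the limits $Z_t(p)$ exist and may be computed in boxes or on cylinders. We take $t$-derivatives on cylinders, where there are no corners.

\begin{lemma}\label{size}
If $2k$ walls are at mutual distances $\asymp L$, then moving one of them by two columns multiplies $Z(p)$ by $1+O(1/L)$. Moreover $Z(p)\asymp g(L)^k$.
\end{lemma}
\pf A parity-reversing reflection exchanges the two positions of the wall. So in a symmetric half-box with free outer boundary the factor is exactly $1$. Changing the conditions at distance $cL$ alters it by $O(\alpha_1(L))=O(1/L)$. This gives the first claim, and also $g(n)\asymp g(L)$ for $n\asymp L$. The second claim follows because the interactions between the odd intervals lie in $[0,C]$. \qed

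\section{Proof of Theorem 1.1}\label{secpf}
Throughout this section $t=1$. Let $S$ be the set of walls to the right of $p_4$, and write $Z_{12S}$ for $Z(p_1,p_2,S)$, and so on. We will prove
\begin{equation}\label{dodgson}
Z_{1234S}Z_S-Z_{12S}Z_{34S}=Z_{14S}Z_{23S}-Z_{13S}Z_{24S}+o\big(g(L)^{2+|S|}\big).
\end{equation}
Pfaffians satisfy this identity exactly \cite{knuth}. By Lemma~\ref{size} we may divide by $Z_S$, and Theorem~\ref{pfaff} follows by induction on $k$.

\subsection{Two exchanges}
We work in a very large half-box with $+$ on its other three sides. All estimates are uniform in its size. Let $b=[p_2+2,p_3]$, and let $d$ be the boundary outside $[p_1,p_4]$. Consider two ensembles of pairs. In both, the two samples have the walls $S$ on $d$.
\begin{itemize}
\item In $\P_+$, the sample $\sigma$ is $+$ on $[p_1,p_4]$, and $\sigma'$ is $-$ there except on $b-1$.
\item In $\P_-$, the sample $\sigma'$ is $-$ on $[p_1,p_4]$, and $\sigma$ is $+$ there except on $b$.
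\end{itemize}
Let $W_\pm$ be the total weights of the ensembles, normalized as $Z$ is. In each ensemble the two boundary conditions differ on two intervals. Let $X$ be the event that a positive path joins these intervals.

By (\ref{swap}), the left side of (\ref{dodgson}) is $W_+\P_+(X)$. The main term on the right is $W_-\P_-(X)$, once $p_2$ is replaced by $p_2+2$. That replacement is harmless by Lemma~\ref{size}.

Now shift the independent set $\sigma'$ one step to the right, and call the result $\sigma''$. The shift reverses the signs of its boundary condition. Between $p_1+1$ and $p_4$, the conditions for $\sigma$ and $\sigma''$ are both $+$ except on $b$, where they are opposite. The two ensembles differ only in which of $\sigma,\sigma''$ has $-$ on $b$.

Let $Y$ be the union of the clusters of $(\sigma,\sigma'')$ that meet $b$. Let $G\subset X$ be the event that some positive path of $(\sigma,\sigma')$ realizing $X$ stays at distance more than $3$ from $Y\cup b$.

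On $G$, this path separates $Y$ from $d$. Exchanging $\sigma$ and $\sigma''$ on $Y$ therefore produces a legal pair of the other ensemble. The exchange preserves the weight, the set $Y$ and the path, and it is its own inverse. Hence
\[W_+\P_+(G)=W_-\P_-(G).\]
It remains to show that $\P_\pm(X\setminus G)\to0$.

\subsection{Near misses}
In this subsection adjacency includes diagonal adjacency. Fix $\eta>0$. Let $M$ be a set of vertices, each joined within $M$ to the bottom row by edges of $\Z^2$. Let $T\subset M$ consist of vertices at height at least $\eta L$ and within distance $L/\eta$ of the origin.

Suppose that $\sigma$ is conditioned to be $+$ on a set containing $M$, while $\sigma'$ has only its boundary condition. Let $N$ be the set of vertices joined to $d$ by closed paths. We say that a set \emph{touches} if it meets or is adjacent to $M$.

\begin{lemma}\label{miss}
The probability that $N$ comes within distance $5$ of $T$ but does not touch tends to $0$ as $L\to\infty$, uniformly in $M$.
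\end{lemma}
\pf When a closed component is explored completely, its revealed frontier is positive. Such a frontier, like the conditioning on $M$, is favorable for positive circuits.

For $r\le\eta L/100$, let $T_r$ be a maximal $r$-separated subset of $T$. Let $B(y,\rho)$ be the box of radius $\rho$ about $y$. Let $A(y,\rho)$ be the event that the set of vertices joined to $d$ by closed paths avoiding $B(y,\rho)$ is adjacent to that box and does not touch. This event depends only on the exterior of the box. Put
\[n(r)=\sum_{y\in T_r}\P\big(A(y,10r)\big).\]

\emph{Step 1: $n(r)\le C$ for all $r\ge r_0$.} The bound is trivial when $r\asymp\eta L$, so it suffices to prove $n(r/10)\le C+n(r)/2$.

Take $y'\in T_{r/10}$, and $y\in T_r$ within distance $r$ of it. Then $A(y',r)\subset A(y,10r)$. A \emph{strand} at $y'$ is a closed component of the annulus $B(y',5r)\setminus B(y',4r)$ that crosses it. Explore the strands one at a time. After each, a positive circuit rules out any further strand with probability at least $c$. So, given the exterior of $B(y,10r)$, there are $m$ or more strands with probability at most $(1-c)^m$.

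Each $y$ serves boundedly many $y'$. We can thus fix $m$ so that configurations with $m$ or more strands contribute at most $n(r)/2$ to $n(r/10)$.

For the remaining configurations, split $T_{r/10}$ into boundedly many classes, so that within a class the boxes $B(y',5r)$ are disjoint and non-adjacent. Fix a class, and explore $N$ by alternating two moves:
\begin{itemize}
\item extend the known part of $N$ as far as possible outside all the boxes;
\item choose a box that it is ready to enter, and extend it as far as possible inside that box. Call this move a \emph{test}.
\end{itemize}
Stop after the first move that produces a touch, or when $N$ is exhausted.

Before a test at $y'$, let $\rho$ be the distance from $y'$ to the revealed vertices, capped at $3r$. Call the test a \emph{success} if $\rho>r$ and the test lowers $\rho$ by at least $r/m$.

On $A(y',r)$ the exploration gets adjacent to $B(y',r)$ by the time it stops, since every touching path passes through that box. Each test that lowers $\rho$ supplies a new strand. So if there are fewer than $m$ strands, some test at $y'$ succeeds.

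Given the past, success is a decreasing event. So is the existence of a $+$ circuit of $\sigma'$ around $y'$ between radii $\rho-r/m+2$ and $\rho-r/(2m)$. The box of radius $\rho$ is unexplored and $\sigma'$ is not conditioned on $M$, so this circuit has conditional probability at least $c(m)$. It is closed, and it meets $M$ because $y'\in M$. If both events occur, the test produces a touch.

By FKG, the conditional probability that a test touches is thus at least $c(m)$ times the probability that it succeeds. At most one test touches. The expected number of successes is therefore at most $1/c(m)$, which proves Step 1.

\emph{Step 2.} Explore $N$ outside the union of the boxes $B(y,10r)$, $y\in T_r$. Let $k(r)$ be the number of boxes adjacent to the set found. If $N$ does not touch, $A(y,10r)$ holds for each of them. So Step 1 gives
\[\P\big(k(r)>k,\ N\text{ does not touch}\big)\le C/k.\]

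Suppose that $1\le k(r)\le k$. The set $N$ can continue only from the explored vertices adjacent to those boxes, and these are at distance at least $9r$ from $T$. All other conditioning nearby is favorable. Cover the points at distance $2r$ from these vertices by $O(k)$ boxes of radius $r/10$. With probability at least $c^k$, each of them is closely surrounded by a positive circuit. In that case $6r\le\operatorname{dist}(N,T)\le11r$.

These last events are disjoint for $r=10^jr_0$. So among $j\le h$ there is one with $\P(1\le k(r)\le k)\le c^{-k}/h$. Since $\operatorname{dist}(N,T)\le5$ forces $k(r)\ge1$, the probability in the lemma is at most $C/k+c^{-k}/h$. Let $L$, then $h$, then $k$ tend to infinity. \qed

\subsection{The exchanges do not interfere}
We treat $\P_-$. The argument for $\P_+$ is the same with the two samples and the two signs interchanged.

Starting from $b$, explore the occupied odd vertices of $\sigma$ that can be reached by steps of $\ell^1$-length at most $2$ through such vertices. Let $M$ consist of these vertices, their neighbors, and the even vertices of $b$. Then $Y\subset M$, and $M$ is closed and depends only on $\sigma$.

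Given $M$, the law of $\sigma$ off $M$ is that of a sample conditioned to be $+$ on $M$ and its outer boundary. We use this sample to extend $\sigma$ into $M$. On $X$, the set $N$ of vertices joined to $d$ by closed paths does not touch $M$, so it is unchanged by the extension. Also on $X$, the frontier of $N$ contains a positive path $\Gamma$ realizing $X$.

Fix $\eta\ll\eta'\ll1$. We show that, on $X$, the path $\Gamma$ is unlikely to come within distance $3$ of $Y\cup b$.

\emph{Near the outer walls, and far away.} Given $N$, the sample $\sigma$ has the $+$ condition along $\Gamma$. On the side of $b$ it therefore dominates the measure whose boundary is $+$ except on $b$. In that measure, each dyadic half-annulus contains a $+$ half-circuit with conditional probability at least $c$. Hence, except with probability $O(\eta'^{\,c})$, the set $M$ stays within distance $L/\eta'$ of the origin and avoids the half-boxes of radius $\eta'L$ about $p_1$, $p_4$ and the points of $S$.

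\emph{Near $p_2$ and $p_3$.} Given $M$, the boundary near these points is favorable for positive paths of the extended pair. Positive half-circuits keep $N$ out of the half-boxes of radius $2\eta'L$ about them, except with probability $O(\eta'^{\,c})$.

\emph{Near the rest of the boundary.} Cover the remaining boundary within distance $L/\eta'$ by $O(1/(\eta\eta'))$ half-boxes of radius $2\eta L$. Over $b$ and $d$, the samples $\sigma,\sigma'$ have the same boundary condition. Over the other two intervals, $\sigma,\sigma''$ do. By Theorem~\ref{infl}(c) and (d), each half-box of the first kind is visited by $\Gamma$ with probability $O((\eta/\eta')^{3/2})$. The same bound holds for visits of $Y$ to each half-box of the second kind. The total tends to $0$ with $\eta$.

\emph{In the bulk.} Let $T$ be the part of $M$ at height at least $\eta L$ and within distance $L/\eta$ of the origin. Any remaining close approach puts $N$ within distance $5$ of $T$. Lemma~\ref{miss}, applied conditionally on $M$, shows that this has probability $o(1)$.

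Letting $L\to\infty$, then $\eta\to0$, then $\eta'\to0$ gives $\P_-(X\setminus G)\to0$. This proves (\ref{dodgson}) and Theorem~\ref{pfaff}. \qed

\section{Proof of Theorem 1.2}\label{secmain}
Lengths such as $xL$ are rounded to even integers. By Lemma~\ref{size}, any sequence of scales has a subsequence along which $g(xL)/g(L)$ converges locally uniformly on $(0,\infty)$. Call the limit $K(x)$. By Theorem~\ref{pfaff} it suffices to show that $K(x)=1/x$. The statement $g(n)=n^{-1+o(1)}$ then follows from $g(2L)/g(L)\to1/2$ and Lemma~\ref{size}.

\subsection{The kernel and its properties}
\begin{lemma}\label{kernel}
The function $K$ is completely monotone and $K(x)\asymp1/x$. The function $\varphi=-K'/K$ is decreasing, and $\varphi(R)-\varphi(3R)\ge c/R$.
\end{lemma}
\pf Condition on column $0$ in the partition function with odd interval $[-n,n']$. The two halves are mirror images, so $g(n+n')$ is a positive semidefinite kernel. The same holds for $K(x+y)$. By Widder's theorem, $K(x)=\int e^{-Ex}\,d\nu(E)$ for a positive measure $\nu$. Lemma~\ref{size} gives $|\varphi(x)|\le C/x$, so $\nu$ is supported on $[0,\infty)$. Thus $K$ is completely monotone and $\varphi$ decreases.

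By Theorem~\ref{pfaff}, the interaction $J$ of the intervals $[x_1L,x_2L]$ and $[x_3L,x_4L]$ satisfies, in the limit,
\[e^J-1=\frac{K(x_4-x_1)K(x_3-x_2)-K(x_3-x_1)K(x_4-x_2)}{K(x_2-x_1)K(x_4-x_3)}.\]
For the points $0,R,2R,3R$ we have $J\ge c$. Hence $K(R)K(3R)\ge(1+c)K(2R)^2$, which gives the bound on $\varphi(R)-\varphi(3R)$.

Now use the points $0,x,R,4R$ with $x\le cR$. By that bound, the right side is $\asymp(x/R)K(R)/K(x)$. By Theorem~\ref{infl}(c) and (d), the left side is $\asymp(x/R)^2$. So $K(R)/K(x)\asymp x/R$. \qed

Extend $K$ to an odd function. For $x>0$ and $u\ne0,x$, put
\[q(u;x)=-\frac{K'(u)K(x-u)+K(u)K'(x-u)}{K(x)}.\]
Expanding the four-point Pfaffian gives, for each possible position of $u$,
\begin{equation}\label{probe}
\lim_{L\to\infty}\frac1{g(L)}\left[\frac{Z(\{0,xL,uL,(u+\varepsilon)L\})}{Z(0,xL)}-g(\varepsilon L)\right]=\varepsilon\,q(u;x)+O(\varepsilon^2).
\end{equation}
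Lemma~\ref{kernel} shows that $q(3;2)>0$.

\subsection{Raising the boundary}
For a set $p$ of walls, let $e_t(s;p)$ be $\langle f_s\rangle$ minus its value when all columns have the sign of column $s$. The two uniform states are unit translates of each other, so
\begin{equation}\label{deriv}
\partial_t\log Z_t(p)=\sum_se_t(s;p)+|p|\,a_t,
\end{equation}
where $a_t$ does not depend on $p$.

Let the walls be at mutual distances $\asymp L$, and let $s$ be at distance $\ell$ from the nearest one. Theorem~\ref{infl} gives
\begin{equation}\label{e1}
|e_t(s;p)|\le C\beta_t(\ell).
\end{equation}
Suppose now that $\ell\le cL$, and that $s'$ is in the same position relative to a wall of another such set $p'$. A discrepancy must first reach distance $O(\ell)$ from the wall, which has probability at most $C\alpha_t(L)/\alpha_t(\ell)$, and must then affect $f_s$. Hence
\begin{equation}\label{e2}
|e_t(s;p)-e_t(s';p')|\le C\beta_t(\ell)\,\ell/L.
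\end{equation}

Sum these bounds and use $\int\beta_t(\ell)\,dt\le C\ell^{-2}$. It follows that $\log(Z_t(p)/g_t(L)^{|p|/2})$ varies by $O(L^{-1}\log L)$ as $t$ ranges over $[0,1]$. So (\ref{probe}) holds for $Z_t$ and $g_t$, uniformly in $t$.

Define
\[I_r(x)=\int_{|u|>r,\ |u-x|>r}q(u;x)\,du.\]

\begin{lemma}\label{ward}
For all $x,x'>0$ we have $I_r(x)-I_r(x')\to0$ as $r\to0$.
\end{lemma}
\pf Put $p=\{0,xL\}$ and $p'=\{0,x'L\}$. By (\ref{raise}) and (\ref{deriv}),
\begin{equation}\label{zero}
\int_0^1\sum_s\big(e_t(s;p)-e_t(s;p')\big)\,dt=0.
\end{equation}
We evaluate the two sums away from the walls and compare them near the walls.

\emph{Away from the walls.} Let $s/L\to u\ne0,x$. After a unit shift if $0<u<x$, the geometry near $s$ is uniformly $+$. Then $e_t(s;p)=\delta(-f_s)$, where the outer pair $\delta$ compares the uniform state with the state having walls $p$.

Apply Theorem~\ref{infl}(b) to the following data:
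\begin{itemize}
\item the function $-f_s$, and minus the likelihood ratio for inserting an odd interval of length $\varepsilon L$ at $s$;
\item the pair $\delta$, and the pair $\delta_*$ belonging to $(u,x)=(3,2)$, translated to $s$.
\end{itemize}
The values of the two pairs on the second function are given by (\ref{probe}). Letting $L\to\infty$ and then $\varepsilon\to0$ yields
\[\frac{e_t(s;p)}{\delta_*(-f_s)}\longrightarrow\frac{q(u;x)}{q(3;2)},\]
uniformly in $t$ and locally uniformly in $u$.

The denominator is $\asymp\beta_t(L)$. It takes two values, according to the height of the marked vertex, and these alternate from column to column. By (\ref{e1}) and Theorem~\ref{infl}(d), the columns with $|s|>AL$ contribute $O(A^{-1/2}L\beta_t(L))$. Therefore the sum of $e_t(s;p)$ over columns farther than $rL$ from both walls is
\[w_t(L)\,\big(I_r(x)+o(1)\big).\]
Here $w_t(L)\asymp L\beta_t(L)$ does not depend on $x$ or $r$.

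\emph{Near a wall.} Translate so that the corresponding walls of $p$ and $p'$ coincide. The two states then form an outer pair $\delta$ at radius $cL$ in the wall geometry. Up to a common sign, the difference of the terms in column $s$ is $\delta(f_s)$.

Pair each $+$ column $s$ with its mirror image $s^*$ in the wall, and let $\ell$ be their distance from it. The functions $-f_s$ and $f_{s^*}$ are increasing. Reflection in the wall reverses parity, so $\delta_{cL}(-f_s)=\delta_{cL}(f_{s^*})$ exactly. Theorem~\ref{infl}(b) and the bound (\ref{e2}) now give
\[|\delta(f_s)+\delta(f_{s^*})|\le C(\ell/L)^\theta\,\beta_t(\ell)\,\ell/L.\]
Use Theorem~\ref{infl}(d) with $\varepsilon=\theta/2$. The sum over $\ell\le rL$ is then at most $Cr^{\theta/2}L\beta_t(L)$.

Insert both estimates in (\ref{zero}), divide by $\int_0^1w_t(L)\,dt$, and let $L\to\infty$. This gives $|I_r(x)-I_r(x')|\le Cr^{\theta/2}$. \qed

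\subsection{Solving the equation}
Regard $K$ as a principal value distribution. Its Fourier transform is $-2iF$, where $F$ is odd and
\[F(\omega)=\int_0^\infty K(x)\sin(\omega x)\,dx=\int\frac{\omega}{\omega^2+E^2}\,d\nu(E).\]
Since $K$ is decreasing and $K(x)\asymp1/x$, the first formula shows that $F$ is bounded. The second gives $F(\omega)\ge cK(1/\omega)/\omega\ge c$ for $\omega>0$.

The distribution $K$ is the sum of a compactly supported one and a smooth $L^2$ function. So $K*K$ is defined, has transform $-4F^2$, and is given away from $0$ by the principal value integral. Use the symmetry $u\mapsto x-u$ and integrate by parts at $|u-x|=r$. As $r\to0$ this gives
\[I_r(x)=4K(r)-\frac{2(K*K)'(x)}{K(x)}+o(1).\]

By Lemma~\ref{ward}, there is a constant $\kappa$ such that $(K*K)'=\kappa K$ away from the origin. Hence
\[2\omega F(\omega)^2-\kappa F(\omega)\]
is a polynomial in $\omega$. It is odd and grows at most linearly, so it is a multiple of $\omega$. Letting $\omega\downarrow0$ and using $F\ge c$ gives $\kappa=0$. Then $F$ is constant on $(0,\infty)$, so $K$ is a multiple of $1/x$. Finally $K(1)=1$. \qed

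\section{Crossings and influence: bounds and limits}\label{bounds}
\subsection{Proof of Theorem \ref{cross}}
By \cite{bgrt} we may assume $\lambda\le6$. Until the last paragraph, constants in this subsection do not depend on $\lambda$. All lengths exceed a fixed constant.

We use the following theorem \cite{kst}. For each $\rho\ge1$ there is a homeomorphism $\psi_\rho$ of $[0,1]$ with this property. Consider any positively associated bond percolation on $\Z^2$ that is invariant under the lattice symmetries. If it crosses a rectangle of aspect ratio $\rho$ the short way with probability $q$, then it crosses it the long way with probability at least $\psi_\rho(q)$.

\begin{lemma}\label{square}
Let $Q$ be a square whose center is the center of a unit square. Fix the configuration outside $Q$, and condition on any decreasing event. With probability at least $1/2$, all horizontal $-$ crossings of $Q$ are connected within $Q$ by $-$ paths. The same holds for vertical crossings.
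\end{lemma}
\pf Reveal the highest and lowest crossings. The law between them is more favorable to $-$ paths than that of $Q$ with $-$ on the top and bottom and $+$ on the sides. The quarter turn of $Q$ reverses parity, so by duality the latter law has a vertical $-$ crossing with probability at least $1/2$. By FKG, the decreasing event only helps. \qed

\begin{lemma}\label{push}
Consider the strip $\Z\times[1-n,n]$, with $+$ below and $-$ above. Put $h=\lfloor n/2\rfloor$ and $R_w=[0,w]\times[1-h,h]$. Then $R_\ell$ has a horizontal $-$ crossing with probability at least $c^{1+\ell/n}$.
\end{lemma}
\pf Let $H(w)$ and $V(w)$ be the probabilities of horizontal and vertical $-$ crossings of $R_w$. Duality and reflection in the midline give $H(w)+V(w)\ge1$. If $V(\ell)<1/2$ we are done. Otherwise let $w$ be the least even integer $w\ge h/2$ with $V(w)\ge1/2$.

We claim that $H(w)\ge c$. If $V(w-2)<1/2$, this follows from finite energy. If not, then $w\le h/2+2$. In that case Lemma~\ref{square} joins vertical crossings of $R_w$ and $R_w+(2w,0)$, which gives the claim.

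We lengthen the crossing by the symmetric domain argument of \cite{bdc}. Choose $y_0$ so that $R_w$ has a horizontal crossing ending at height at most $y_0$ with probability at least $H(w)/2$, and likewise for height at least $y_0$. Let $\tau$ be reflection in the line $v_1=w+1/2$, which reverses parity. By FKG and the symmetries of the strip, with probability at least $c$ there are:
\begin{itemize}
\item a horizontal $-$ crossing $\Gamma_1$ of $R_w$, ending at height at most $y_0$;
\item a $-$ path $\Gamma_2$ in $\tau R_w$, from its left side above height $y_0$ to the right half of its bottom side.
\end{itemize}
The second path is assembled from a horizontal and a vertical crossing. Finite energy lets us move endpoints by a few steps, which takes care of parities and ties.

Take $\Gamma_1$ lowest and $\Gamma_2$ outermost. Follow $\tau\Gamma_2$ from the axis until it first crosses $\Gamma_1$. This piece, the final piece of $\Gamma_1$, and their mirror images bound a symmetric region with four sides. Put $-$ on the sides lying on $\Gamma_1$ and $\Gamma_2$, and $+$ on the other two. By duality and symmetry, the $-$ sides are then joined with probability at least $1/2$. The true conditional law is at least as favorable.

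Thus $H(3w/2)\ge c$. Chaining these crossings with vertical crossings of translates of $R_w$ proves the lemma. \qed

Let $u(r)$ be the probability that a $+$ circuit surrounds $\Lambda_r$ within $\Lambda_{2r}$, under the $-$ condition outside $\Lambda_{20r}$.

\begin{lemma}\label{uniform}
The Gibbs state is unique if and only if $u(r)\ge c$ for all $r\ge r_0$.
\end{lemma}
\pf If the bound holds, then in any Gibbs state every box is almost surely surrounded by $+$ circuits. Every Gibbs state then dominates the $+$ state, so there is only one.

Conversely, let $\mu$ be the unique state. The vacant odd diagonals form an invariant, positively associated bond percolation on a copy of $\Z^2$. By duality and parity symmetry, it crosses rectangles the short way with probability at least $1/2$. By \cite{kst}, the circuit in the definition of $u(r)$ has $\mu$-probability at least $2c_0$, for an absolute constant $c_0$. Choose $D$ so large that it has probability at least $c_0$ under the $-$ condition outside $\Lambda_D$.

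Put $k$ copies of $\Lambda_{2r}$ on the horizontal axis, with centers $12r$ apart. Impose the $-$ condition outside the rectangle that extends a distance $D$ beyond them. By FKG, all $k$ copies contain circuits with probability at least $c_0^k$. Condition on the configurations in the copies.

We next find a $-$ path across the rectangle between heights $2r$ and $3r$. The worst case is that the entire band $|v_2|\le2r$ is $+$. Given a $-$ path across the rectangle, revealed from above, Lemma~\ref{push} supplies another whose height above the band is smaller by a factor $4/5$. We iterate, starting from the top of the rectangle. The logarithms of the costs are dominated by a geometric series, so the total cost is at least $c(D,r)c^k$. The same holds below the band.

Now apply Lemma~\ref{square} in a square of side about $6r$ in each gap between copies. At a further cost $2^{-k}$, every copy except the first and last is enclosed by a $-$ circuit within distance $20r$ of its center.

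On the other hand, reveal the outermost such $-$ circuit around every fourth copy. This shows that the whole event has probability at most $u(r)^{k/4-2}$. Letting $k\to\infty$ gives $u(r)\ge c$. \qed

The condition in Lemma~\ref{uniform} is closed in $\lambda$, so the set of activities with a unique Gibbs state is closed.

Let $\pi(r)$ be the probability that a positive path joins $\Lambda_r$ to the boundary of $\Lambda_{2r}$, when $\sigma$ and $\sigma'$ have the $+$ and $-$ conditions outside $\Lambda_{3r}$. This is the largest value over all boundary conditions. Exchanging clusters shows that $m(R)$ is the probability, for the extreme pair on $\Lambda_R$, that a positive path joins the origin to the boundary.

A Peierls argument on boxes now gives an absolute $\varepsilon_0>0$ such that, if $\pi(r)<\varepsilon_0$ for one $r$, then $m$ decays exponentially. Conversely, exponential decay gives $\pi(r)\to0$ by a union bound. So exponential decay is an open condition in $\lambda$, and it implies uniqueness. A boundary point of the coexistence region therefore has a unique Gibbs state and no exponential decay. That is, it is critical.

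Finally let $\lambda$ be critical, so that $\pi(r)\ge\varepsilon_0$ for every $r$. Chaining the circuits of Lemma~\ref{uniform} gives the assertions about $+$ and $-$ circuits. Under $\mu\otimes\mu$, with probability at least $c$, the annulus $\Lambda_{3r}\setminus\Lambda_{2r}$ contains a $+$ circuit of $\sigma$ and a $-$ circuit of $\sigma'$. Inside them the pair dominates the extreme pair on $\Lambda_{3r}$. So positive paths cross rectangles the short way with probability at least $c$. The positive set is positively associated, and its law is invariant under all lattice symmetries, since we may interchange the samples. By \cite{kst}, positive circuits have probability at least $c$ under $\mu\otimes\mu$. Under arbitrary boundary conditions, first find a $+$ circuit of $\sigma$ and a $-$ circuit of $\sigma'$ farther out. Inside them the pair dominates $\mu\otimes\mu$. \qed

\subsection{Proof of Theorem \ref{infl}(a)--(c)}
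A closed path can be attached to a $+$ boundary using a $+$ path of $\sigma'$, and to a $-$ boundary using a $-$ path of $\sigma$. So any annulus or half-annulus of fixed shape is blocked with probability at least $c$. By (\ref{swap}), the extreme switches on its two sides have interaction at most $C$. The logarithm of the partition function is supermodular, so this bounds all interactions and density ratios across it. The lower bound in (a) follows from (\ref{swap}) and the crossing bounds. When $t<1$ we apply it to the stage of the switch that only deletes vertices.

For (b) and (c), we may assume by Strassen's theorem that the outer pair is given by two ordered configurations outside $Q_R$. Sample $\sigma,\sigma'$ independently. Let $\mathcal C$ be the union of the clusters that reach outside $Q_R$. These clusters are positive.

\begin{lemma}\label{harnack}
Let $f$ be increasing on $Q_r$, and let $R\ge100r$. Then
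\[\delta(f)\asymp a_r(f)\,\P(\mathcal C\text{ reaches }Q_{20r}),\]
where $a_r(f)\ge0$ does not depend on the outer pair.
\end{lemma}
\pf For a union $U$ of positive components of $Q_r$, let $\Phi(U)$ be $f(\sigma)$ minus the value of $f$ after $\sigma$ is changed to $-$ on $U$. Given the pair in $Q_r$, this is a nonnegative increasing function of $U$. Exchanging all clusters other than those in $\mathcal C$ shows that
\[\delta(f)=\E\,\Phi(\mathcal C\cap Q_r).\]

Let $U_\rho$ be the set of vertices of $Q_r$ joined by positive paths to the boundary of $Q_\rho$. Define $a_r(f)=\E_0\Phi(U_{4r})$, where $\E_0$ uses any fixed condition outside $Q_{100r}$. Since $\mathcal C\cap Q_r\subset U_{4r}$, the upper bound follows from (a).

For the lower bound, condition on the pair in $Q_r$. Let $B$ be the box of radius $r$ at height $10r$ above the center. Let $U^B$ be the set of vertices of $Q_r$ joined to $B$ by positive paths. We claim that
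\begin{equation}\label{carleson}
\E\,\Phi(U_{4r})\le C\,\E\,\Phi(U^B),\qquad
\P(\mathcal C\text{ reaches }Q_{20r})\le C\,\P(\mathcal C\text{ reaches }B).
\end{equation}
If $\mathcal C$ reaches $B$ and a positive circuit closely surrounds $B$, then $U^B\subset\mathcal C$. So (\ref{carleson}), FKG and (a) give the lower bound.

To prove the first inequality, put $\rho_j=2r+2^{1-j}r$ and $h_j=2^{-j}r/A$, where $A$ is a large constant. Let $V_j$ be the part of $Q_{\rho_j}\setminus Q_{\rho_{j+1}}$ at height at least $h_j$. Let $U'_j$ be the set of vertices of $Q_r$ joined to $V_j$ by positive paths.

Below $V_j$ lie two channels along the boundary, each of aspect ratio $A$. Given the pair in $Q_{\rho_{j+1}}$, both are blocked by closed paths except with probability $e^{-cA}$. When they are blocked, $U_{\rho_j}\subset U'_j$. Hence
\[\E\,\Phi(U_{\rho_j})\le\E\,\Phi(U'_j)+e^{-cA}\,\E\,\Phi(U_{\rho_{j+1}}).\]

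Cover $V_j$, and a route from it to $B$, by $O(A+j)$ boxes whose sizes are a small multiple of their heights. With probability at least $e^{-C_1(A+j)}$, positive circuits around these boxes form a connected network that reaches $B$. Here $C_1$ does not depend on $A$. In that case $U'_j\subset U^B$. So by FKG,
\[\E\,\Phi(U'_j)\le e^{C_1(A+j)}\,\E\,\Phi(U^B).\]
Once $h_j$ is bounded, finite energy gives the same bound, up to a constant, for $U_{\rho_j}$ itself. Choose $A$ with $cA>C_1+1$, iterate, and sum the geometric series.

The second inequality is proved in the same way, with radii increasing from $20r$ to $40r$. \qed

Write $f\preceq f'$ if $f'-f$ is increasing. Let $Pf$ be the conditional expectation of $f$ given the exterior of $Q_{100r}$. It is an increasing function on $Q_{101r}$. Lemma~\ref{harnack} says that, for increasing $f,f'$ with $Pf'$ nonconstant, there is $\kappa\ge0$ with
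\[c\kappa Pf'\preceq Pf\preceq C\kappa Pf'.\]
Suppose that $af'\preceq f\preceq a'f'$. Apply the last display to $f-af'$ and to $a'f'-f$. It follows that $Pf$ and $Pf'$ satisfy a comparison of the same kind, with $a'-a$ reduced by a factor $1-c$. Iterating over $\asymp\log(R/r)$ scales proves (b).

For (c), the probability in Lemma~\ref{harnack} is $\asymp1$ for the extreme pair with $R\asymp r$, by the crossing bounds. The same is true for a switch of scale $R\asymp r$. Taking $f=\sigma_o$ gives $a_r(\sigma_o)\asymp\gamma(r)$, the doubling property, and the estimate for $\delta(\sigma_o)$. For general $R$ it shows that the probability in the lemma is $\asymp\gamma(R)/\gamma(r)$ for the extreme pair, which bounds all other pairs.

Finally, let $f$ be the likelihood ratio of a switch of scale $r$, normalized to have mean $1$. By (a) it is $\asymp1$, and $a_{Cr}(f)\asymp1$. Its interaction with a distant switch is $\asymp\delta(f)$, and the last assertion of (c) follows from the lemma. \qed

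\subsection{Proof of Theorem \ref{infl}(d)}
Let $B_R$ be the switch on the box of side $R/2$ centered at height $R$ above the center.

In the wall geometry, moving the wall by two columns is a bounded switch. By (b), (c) and finite energy, its interaction with $B_R$ is $\asymp\alpha_t(R)$, for every position of the wall within distance $R$ of the center. Adding over these positions gives the interaction of two switches of scale $R$, which is $\asymp1$. Hence $\alpha_t(R)\asymp1/R$.

In the uniform $+$ geometry, decreasing $t$ from $1$ to $0$ raises the boundary by two rows. The interaction of this switch with $B_R$ is
\[\int_0^1\sum_s\delta(-f_s)\,dt,\]
where $\delta$ is the outer pair created by $B_R$. The terms are nonnegative and at most $C\beta_t(R+|s|)$, and they are $\asymp\beta_t(R)$ for $|s|\le R$. Raising the boundary $\lfloor R/10\rfloor$ times has total interaction $\asymp1$, by (\ref{swap}) and the crossing bounds.

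Write $\bar\beta=\int_0^1\beta_t\,dt$. The terms with $|s|\le R$ show that $\bar\beta(R)\le C/R^2$. Then, for any $A\ge1$,
\[c\le CR\sum_s\bar\beta(R+|s|)\le CAR^2\bar\beta(R)+C/A.\]
Taking $A$ large gives $\bar\beta(R)\ge c/R^2$.

Now fix a large $A$, and let $J_t$ be the interaction of $B_r$ and $B_{Ar}$. By (c), we have $J_t\asymp\beta_t(Ar)/\beta_t(r)$, and this is at least $c(A)$. Also
\[|\partial_tJ_t|\le C\sum_s\beta_t(r+|s|),\]
so $|J_t-J_1|\le C/r$. For large $r$, it follows that $\beta_t(Ar)\asymp J_1\beta_t(r)$ for all $t$, with constants independent of $A$. Integrating over $t$ gives $J_1\asymp A^{-2}$. Bounded $A$ is covered by doubling. Iterating with one sufficiently large $A$ gives the bounds with $\varepsilon$. \qed

\end{document}
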